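\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Breakdown of Prandtl's expansion]{Finite time breakdown of Prandtl's expansion\\ for a monotone boundary layer in two dimensions}
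\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Prandtl's boundary layer expansion is known to hold for a short time for analytic data, and to be unstable under perturbations that are chosen as functions of the viscosity. We prove that it is false for a two-dimensional flow whose data do not depend on the viscosity. The flow is driven by a smooth uniform outflow, there is no body force, and the initial velocity is small, Gevrey regular and supported away from the wall. The Euler and Prandtl solutions stay smooth, and the layer satisfies Oleinik's monotonicity condition. Nevertheless, at every time of a prescribed interval, the Navier--Stokes velocity in the layer has no limit as the viscosity tends to zero, even in the sense of distributions.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the range of validity of the boundary layer theory proposed by Prandtl in 1904. Consider a plane incompressible flow of viscosity $\nu$ along a flat wall, in $\Omega=\TT\times\RR_+$ with $\TT=\RR/2\pi\ZZ$, under a uniform outflow $U(t)$:
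\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu,\qquad \operatorname{div}u^\nu=0,\\
u^\nu|_{y=0}=0,\qquad \lim\limits_{y\to+\infty}u^\nu=U(t)e_1,\\
u^\nu|_{t=0}=u_0 .
\end{array}\right.
\end{equation}
The pressure follows the Bernoulli law, so that $p^\nu+U'(t)x$ is periodic. Equivalently, the fluid is at rest at infinity and the wall slides with speed $-U(t)$. If $U(0)=0$ and $u_0\in C_c^\infty(\Omega)$ is divergence free, there is a unique global solution with $u^\nu-Ue_1$ in the energy class. Prandtl's expansion asserts that, as $\nu\to0$,
\begin{equation}\label{ansatz}
u^\nu=u^\nu_{\rm app}+o(1),\qquad u^\nu_{\rm app}=u^E(t,x,y)+\big(u^P(t,x,y/\sqrt\nu)-u^E_1(t,x,0)\big)e_1 .
\end{equation}
Here $u^E$ solves the Euler equations. When $u^E_1(t,x,0)=U(t)$, the profile $u^P$ solves the Prandtl equation
\begin{equation}\label{prandtl}
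\left\{\begin{array}{l}
u_t+uu_x+vu_Y-u_{YY}=U'(t),\qquad u_x+v_Y=0,\\
u|_{Y=0}=v|_{Y=0}=0,\qquad \lim\limits_{Y\to+\infty}u=U(t),\qquad u|_{t=0}=0 .
\end{array}\right.
\end{equation}

The Prandtl equation itself is by now well understood. Under the monotonicity condition $u_Y>0$ it was solved by Oleinik \cite{OS}, and by energy methods in \cite{AWXY,MW}; see \cite{JLY} for global regularity. Without monotonicity it is linearly ill-posed in Sobolev spaces \cite{GD} and well-posed in the Gevrey class $2$ \cite{DG}. Li, Wu and Xu \cite{LWX} showed that monotone Sobolev solutions become Gevrey regular in $x$ at positive times. One of their motivations was that \eqref{ansatz} had been justified for very regular data. The hope of reaching \eqref{ansatz} for Sobolev data through such a smoothing effect is made explicit in \cite{CXX}.

The expansion \eqref{ansatz} holds for a short time if the data are analytic (Sammartino and Caflisch \cite{SC}), or if the initial vorticity vanishes near the wall (Maekawa \cite{Ma2}); see also \cite{NN,KVW}. Around concave layers it is stable in the Gevrey class $3/2$ \cite{GMM1,GMM2}. In the opposite direction, Grenier \cite{Gr} showed that near a shear layer which is unstable for the Euler equations, perturbations of size $\nu^n$ can reach the size $\nu^{1/4}$. Grenier and Nguyen \cite{GN1} showed that they can reach size one, in a time of order $\sqrt\nu\,|\log\nu|$ and with a force of size $\nu^n$; see also \cite{GN2,BG,QR}. These are statements of instability: the perturbation is chosen after the viscosity. They leave open whether \eqref{ansatz} holds for each fixed set of data, as long as $u^E$ and $u^P$ are smooth. Cowley \cite{Co} argued heuristically, in connection with computations of Brinckman and Walker \cite{BW}, that it may not, because exponentially small short waves can be amplified to order one before any singularity forms. We prove that this happens, and for a monotone layer.

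We write $\|f\|_{G^s}=\sup_\gamma\|\partial^\gamma f\|_{L^\infty}/(|\gamma|!)^s$. The main result is the following.

\begin{theorem}\label{main}
Let $0<\tau<1$ and $s>2$. There exist an outflow $U\in C^\infty([0,1])$, flat at $t=0$ and positive for $t>0$, and a divergence free field $u_0\in C_c^\infty(\Omega)$, both independent of $\nu$, with the following properties.
\begin{enumerate}[\quad\rm(i)]
\item The Euler solution is $u^E=U(t)e_1+u_0(x-\int_0^tU,\,y)$. The Prandtl equation \eqref{prandtl} has a smooth solution $u^P(t,Y)$, independent of $x$, with $\partial_Yu^P>0$ for $0<t\le1$ and $Y\ge0$.
\item There are $c>0$ and $\zeta\in C_c^\infty(\RR_+)$ such that, for every $t\in[\tau,1]$,
\begin{equation}\label{fail}
\limsup_{\nu\to0}\Big|\int_0^\infty\!\!\int_\TT\big(u_1^\nu(t,x,\sqrt\nu\,Y)-u^P(t,Y)\big)\,\zeta(Y)u^P(t,Y)\,dx\,dY\Big|\ge c .
\end{equation}
In particular $\limsup_{\nu\to0}\nu^{-\frac1{2p}}\|u^\nu(t)-u^\nu_{\rm app}(t)\|_{L^p(\Omega)}>0$ for all $1\le p\le\infty$.
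\item $\liminf_{\nu\to0}\|u^\nu-u^\nu_{\rm app}\|_{L^\infty([0,1]\times\Omega)}=0$.
\end{enumerate}
Moreover $\|u_0\|_{G^s}$ can be taken arbitrarily small, without changing $U$, $\zeta$ or $c$.
\end{theorem}

\begin{remark}
1). By (ii) and (iii), the family $u^\nu_1(t,x,\sqrt\nu\,Y)$ has no limit in the sense of distributions, for any $t\in[\tau,1]$. So the expansion cannot be repaired by changing the profile, or by averaging out oscillations in $x$.

2). The layer is monotone, does not separate and does not depend on $x$. Hence no regularity theorem for the Prandtl equation can justify \eqref{ansatz} up to the time of separation. The datum vanishes near the wall, as the vorticity does in the short time theorem of \cite{Ma2}. The adverse pressure gradient can be very weak: after a short start-up, $U(t)$ is close to $\sqrt\pi-\eps_0\sqrt t$, with $\eps_0$ as small as we wish.

3). The viscosities which realize \eqref{fail} depend on $t$, and we do not describe the flow after the instability has developed. The theorem does not contradict the convergence $u^\nu\to u^E$ in $L^2$. It makes no claim about generic data or about $U\equiv0$.

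4). The datum is an infinite sum of disjoint circular eddies and thin jets. Finitely many of them act on the layer only through errors $O(e^{-c/\nu})$, which no instability can amplify. But a suitable group of them, which we call a seed, merges by diffusion when $\nu$ is close to one particular value, and then sends an exponentially small potential wave to the wall. The main point is to bound from below the unstable mode which this wave excites, although we know nothing about the spectrum during the start-up. We do this by analytic continuation in time. A second difficulty is that the seeds accumulate, so that each of them must be prevented from radiating towards the others. The last stage, from a small unstable wave to one of size one, follows the idea of Grenier and Nguyen \cite{GN1} of summing the whole perturbation series in analytic norms. There we use the vorticity formulation of \cite{Ma1} and $L^1$ norms on complex rays, as in \cite{NN}.
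\end{remark}

In Section \ref{s2} we deduce Theorem \ref{main} from three propositions, whose proofs occupy the rest of the paper. Section \ref{s3} contains the linear estimates, and Section \ref{s4} the study of the seeds. Sections \ref{s5} and \ref{s6} treat the nonlinear terms and the remainder. The outflow is constructed in the appendix.

\section{Proof of the main theorem}\label{s2}

Let $u^P(t,Y)$ be the solution of \eqref{prandtl} with $v=0$, given by the heat equation. We set
\[
R=\nu^{-1/2},\quad X=R\Big(x-\int_0^tU\Big),\quad Y=Ry,\quad B=u^P-U,\quad u^\nu=u^P(t,Y)e_1+w(t,X,Y).
\]
Let $\PP$ be the Leray projection and $A$ the Stokes operator with no-slip condition, in the variables $(X,Y)$. Then \eqref{NS} becomes
\begin{equation}\label{eq}
\mathcal E(w):=\partial_tw+Aw-RL(t)w+R\,\PP(w\cdot\nabla w)=0,\qquad L(t)w=-\PP(B\partial_Xw+B_Yw_2e_1).
\end{equation}
Our conventions are $\nabla^\perp=(\partial_Y,-\partial_X)$ and $\curl w=\partial_Yw_1-\partial_Xw_2$.

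We expand $w=\sum_{k\in\ZZ/R}w^k(Y)e^{ikX}$, and put a subscript $k$ on operators acting at the frequency $k$; thus $\nabla_k=(ik,\partial_Y)$ and $\Delta_k=\partial_Y^2-k^2$. For $k\ne0$ the range of $\PP_k$ is $\HH_k=\nabla_k^\perp H_0^1(\RR_+)$. The operator $L_k(t)$ is bounded on $\HH_k$, and $L_0=0$. The propagator of $\partial_t+A_k-RL_k$ is denoted by $S_k(t,t')$. For a single mode, $\|v\|$ is the norm of $L^2(\RR_+)$ and $\|v\|_1=\|v\|+\|\nabla_kv\|$. For a field we put
\[
\|w\|^2=\sum_k\|w^k\|^2,\qquad [w]_0=\sum_k\|w^k\|,\qquad [w]_1=\sum_k\|w^k\|_1 .
\]
Then $\sum_k\|w^k\|_{L^\infty}\le C[w]_1$ and $[v\cdot\nabla w]_0\le C[v]_1[w]_1$. The same holds for the norms restricted to $Y<Y_1$ or to $Y>Y_1$, if $Y_1\ge1$.

Throughout, $R$ is large. We write $a\preceq b$ for $a\le e^{o(R)}b$. A quantity is \emph{negligible} if it is $O(e^{-CR})$ for every $C$.

\medskip\noindent{\bf The boundary layer.} We need a layer whose most unstable frequency hardly changes with time. The following proposition is proved in the appendix.

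\begin{proposition}\label{layer}
For every small $\rho>0$ there exist $\alpha_0\in(0,\frac12)$ and $g_0>0$ with the following property. Put $g(t)=g_0t^{3/2}$ and $I=[\alpha_0,(1+\rho^{2/3})\alpha_0]$. For every small $t_1>0$ there is $U\in C^\infty([0,1])$, flat at $0$ and positive for $t>0$, such that:
\begin{enumerate}[\quad\rm(a)]
\item $B$ is smooth on $[0,1]\times[0,\infty)$, $0<B_Y\le t^{-1/2}$ for $t>0$, and $|\partial_Y^jB|\le C_je^{-|Y|^2/8}$.
\item For $t\ge t_1$, $B$ is holomorphic in $Y$ for $|\arg Y|\le\pi/8$. For $Y\ge0$, it is holomorphic in $t$ for $t_1/2\le\re t\le2t_1$, $|\im t|\le t_1/2$, and there $|B|+|B_Y|\le Ct_1^{-1/2}$ with an absolute constant $C$. The Gaussian bounds of {\rm(a)} persist in both cases.
\item For $t\in[t_1,1]$ and all $k\in\RR$, the spectrum of $L_k(t)$ lies in $\{\re z<(1+\rho)g(t)\}$. For $\alpha\in I$, $L_\alpha(t)$ has an algebraically simple eigenvalue $\lambda(t)$ with $\re\lambda(t)>(1-\rho)g(t)$, and the rest of its spectrum lies in $\{\re z<g(t)/4\}$.
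\end{enumerate}
\end{proposition}

The spectral projection of $\lambda(t)$ is written $\Pi(t)=\ip{\cdot,\phi^*(t)}\phi(t)$, with $\|\phi\|=1$. We set
\begin{equation}\label{consts}
G(t)=\int_0^tg=G(1)t^{5/2},\qquad \eta=\rho\,G(1),\qquad \kappa=\sqrt\rho\,G(1),\qquad d=\kappa/\alpha_0 .
\end{equation}
The ratios $\eta/\kappa$, $\kappa/G(\tau)$ and $\eta/(\rho^{2/3}G(\tau))$ tend to $0$ with $\rho$. We fix $\rho$ so that they are below a small absolute constant. Next we fix $t_1<\tau/4$ so that $(\sqrt{t_1}+G(t_1))/\eta$ is below a small absolute constant. This determines $U$.

\medskip\noindent{\bf The seeds.} Fix $1<s'<s-1$ and an even function $0\le\varphi\in C_c^\infty(-1,1)$ of Gevrey class $s'$, equal to $1$ near $0$. An \emph{eddy} is a multiple of $\nabla^\perp\varphi(|(x,y)-P|/r)$, and a \emph{jet} is a multiple of $\varphi((y-y_*)/r)e_1$. A field is \emph{elementary} if it is a finite sum of eddies and jets whose closed discs and strips are pairwise disjoint and lie in $\{d<y<2d\}$. An eddy is a steady Euler flow with pressure supported in its disc, and a jet is one with zero pressure. So elementary fields are steady Euler flows.

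Let $d<y_0<2d$, and let $u^\flat$ be an elementary field supported in $\{y>y_0+2l\}$, where $0<l<d/2$. Fix an integer $N\ge4$ with
\begin{equation}\label{N}
(N-1)\alpha_0l\ge2G(1).
\end{equation}
From now on, the $o(R)$ in $\preceq$ and the meaning of ``$R$ large'' may depend on $u^\flat$, $y_0$, $l$ and $N$. They are uniform in the times and in the parameters
\begin{equation}\label{param}
\alpha\in I\cap\ZZ/R,\qquad \tfrac1{4N}\le r\le\tfrac1N,\qquad 5\le D\le R^{3/5},\qquad \tfrac12R^{3/4}\le H\le R^{3/4},\qquad 0\le\beta\le1 .
\end{equation}
With $Y_0=y_0R$, we define a row of eddies and a jet by
\[
\psi_*(X,Y)=\sum_{j\in\ZZ}\cos\Big(\frac{2\pi j}N\Big)\,\varphi\Big(\frac1r\Big|\Big(X-\frac{2\pi j}{N\alpha},\,Y-Y_0\Big)\Big|\Big),\qquad V_*(Y)=\varphi\Big(\frac{Y-Y_0-D}r\Big).
\]
We add a shifted copy, whose role is to cancel the upward radiation:
\[
\psi_0=\psi_*(X,Y)-e^{-\alpha H}\psi_*(X,Y-H),\qquad V_0=V_*(Y)+V_*(Y-H).
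\]
The \emph{seed} is the field $\beta V_0e_1+\beta^2\nabla^\perp\psi_0$. In the variables $(x,y)$ it is elementary and supported in $|y-y_0|\le2R^{-1/4}$.

Let $\psi=e^{t\Delta}\psi_0$ and $V=e^{t\Delta}V_0$ be the heat flows on $\{Y\in\RR\}$. We shall see in Lemma \ref{far} that, below the seed, their interaction creates the harmonic stream function $\beta^3m(t)e^{\alpha Y+i\alpha X}+{\rm c.c.}$, where
\begin{equation}\label{m}
m(0)=0,\qquad m'(t)=-i\alpha R\int_\RR e^{-\alpha Y}\,V_Y\,\psi^\alpha\,dY .
\end{equation}
Fix a smooth $\chi(Y)$, equal to $0$ near $0$ and to $1$ for $Y\ge1$, and put $\xi=\chi e^{\alpha Y}$. Define $h_1,h_2(t),h_3\in\HH_\alpha$ by
\[
\curl h_1=\Delta_\alpha\xi,\qquad \curl h_2=i\alpha(B\Delta_\alpha\xi-B_{YY}\xi),\qquad \curl h_3=\Delta_\alpha^2\xi .
\]
These three vorticities have Gaussian decay. The \emph{linear response} of the layer is $W_L=w_Le^{i\alpha X}+{\rm c.c.}$, where
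\begin{equation}\label{wL}
(\partial_t+A_\alpha-RL_\alpha)w_L=-\beta^3h,\qquad h=m'h_1+m(Rh_2-h_3),\qquad w_L(0)=0 .
\end{equation}

\begin{proposition}\label{response}
{\rm(a)} For every seed and $0\le t\le1$,\ \ $[W_L(t)]_1\preceq\beta^3e^{-\alpha Y_0}e^{R(G(t)+2\eta)}$.

{\rm(b)} Let $T_*\in[\tau,1]$, $\alpha=\alpha_0$ and $H=R^{3/4}$. For $R$ large there exist $r\in[\frac1{2N},\frac1N]$ and $D\in[10,R^{3/5}]$ such that
\[
\|w_L(T)\|\ge\beta^3e^{-\alpha Y_0}e^{R(G(T_*)-5\eta)}
\]
for all $T$ in the set $J(T_*)=\{T\in[\tau,T_*]:\ G(T)\ge G(T_*)-\eta\}$.
\end{proposition}

\begin{proposition}\label{nonlinear}
{\rm(a)} If $u_0=u^\flat$, then $u^\nu-u^\nu_{\rm app}\to0$ in $L^\infty([0,1]\times\Omega)$.

{\rm(b)} There exist $\delta\in(0,1)$ and $\zeta\in C_c^\infty(\RR_+)$, independent of $u^\flat,y_0,l,N$, with the following property. Let $T\in[\tau,1]$, let $R$ be large, and consider a seed such that
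\begin{equation}\label{hyp}
\beta^3e^{-\alpha Y_0}\le e^{-R(G(T)-5\eta)},\qquad \|w_L(T)\|=\delta .
\end{equation}
Then the solution of \eqref{eq} whose initial datum is $u^\flat$ plus the seed satisfies
\begin{equation}\label{mean}
\int_0^\infty w_1^0(T,Y)\,\zeta(Y)u^P(T,Y)\,dY\le-\delta^2/4 .
\end{equation}
\end{proposition}

These two propositions are proved in Sections \ref{s4} and \ref{s6} respectively.

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
{\it Step 1) One seed.} Let $u^\flat$, $y_0$ and $T_*$ be given, and let $K$ be a large integer. For $R=R_0:=K/\alpha_0$ take the seed of Proposition \ref{response}(b), with $\beta$ defined by
\[
\beta^3e^{-Ky_0}=e^{-R_0(G(T_*)-5\eta)} .
\]
Call it $v_K$ in the variables $(x,y)$. Since $Ky_0\le2\kappa R_0$, we have $\beta\le e^{-cK}$. As $s-s'>1$,
\[
\|v_K\|_{G^s}\le\beta\sup_n\,(C_NK)^{n+1}(n!)^{s'-s}\le\beta\exp\big(C_N'K^{1/(s-s')}\big)\longrightarrow0\qquad(K\to\infty).
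\]
We now keep $v_K$ fixed and let the viscosity vary, by taking $R=K/\alpha$ with $\alpha\in I$. In the variables $(X,Y)$ the lengths $r,D,H,Y_0$ are multiplied by $\alpha_0/\alpha$, while $\alpha H$ and $\alpha Y_0=Ky_0$ do not change. Only the relative size of the jets and the eddies changes, by the factor $\alpha_0/\alpha$ which comes from $\nabla^\perp$. We allow this harmless factor in $[\frac12,1]$ in front of $\psi_*$ in the definition of a seed, except in Proposition \ref{response}(b). Then $v_K$ is a seed satisfying \eqref{param} for every $\alpha\in I$.

Let $T\in J(T_*)$. The first condition in \eqref{hyp} holds for all $\alpha\in I$, because $R\le R_0$ and $T\le T_*$. The norm $\|w_L(T)\|$ is continuous in $\alpha$, and it is at least $1$ at $\alpha=\alpha_0$. At the other end of $I$ we have $R_0=(1+\rho^{2/3})R$, and Proposition \ref{response}(a) gives
\[
\|w_L(T)\|\preceq\exp\big(R(12\eta-\rho^{2/3}G(\tau))\big)\longrightarrow0 .
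\]
So $\|w_L(T)\|=\delta$ for some $\alpha\in I$. Hence, if $K$ is large, for every $T\in J(T_*)$ there is $\nu$ with $K\sqrt\nu\in I$ for which the solution with datum $u^\flat+v_K$ satisfies \eqref{mean}.

{\it Step 2) Superposition.} Finitely many sets $J(T_*)$ cover $[\tau,1]$. Let $(T_j)$ run through the corresponding values of $T_*$, each of them infinitely often, and let $2d>y_1>y_2>\dots>d$. Starting from $u^{(0)}=0$, we define $u^{(j)}=u^{(j-1)}+v_{K_j}$ by Step 1, with $u^\flat=u^{(j-1)}$, $y_0=y_j$ and $T_*=T_j$. If $K_j\ge j$ is large, $u^{(j)}$ is elementary and supported in $\{y>y_{j+1}\}$. By Proposition \ref{nonlinear}(a) we can also choose $\nu_j\le1/j$ such that $\|u^{\nu_j}-u^{\nu_j}_{\rm app}\|_{L^\infty}\le1/j$ for the datum $u^{(j)}$.

On the compact set of viscosities $\{\nu:K_j\sqrt\nu\in I\}\cup\{\nu_j\}$, the solution depends continuously on the datum, from $H^2$ to $L^\infty([0,1]\times\Omega)$ and uniformly in $\nu$. So there is $\eps_j>0$ such that the conclusions of stage $j$ persist, with $\delta^2/8$ and $2/j$ in place of $\delta^2/4$ and $1/j$, for every datum supported in $\{d\le y\le2d\}$ which is within $\eps_j$ of $u^{(j)}$ in $G^s$. Given $\eps_0'>0$, we take $K_j$ so large that
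\[
\|v_{K_j}\|_{G^s}\le2^{-j}\min(\eps_0',\eps_1,\dots,\eps_{j-1}).
\]
Then $u_0=\sum_jv_{K_j}$ belongs to $C_c^\infty(\Omega)$, satisfies $\|u_0\|_{G^s}\le\eps_0'$, and is a steady Euler flow. This and Proposition \ref{layer}(a) give (i), while \eqref{fail} and (iii) hold by construction. The statement in $L^p$ follows from H\"older's inequality, since $u^\nu_{\rm app}=u^Pe_1$ for $y<d$.
\end{proof}

\section{Linear estimates}\label{s3}

Let $C_1=\sup B_Y$. The energy estimate and Proposition \ref{layer}(a) give, for all $k$,
\begin{equation}\label{crude}
\|S_k(t,t')\|\le\min\big(e^{C_1R(t-t')},\,e^{R(\sqrt t-\sqrt{t'})}\big).
\end{equation}

\begin{lemma}\label{stokes}
There is an absolute constant $c_0\in(0,\frac12)$ such that the following holds for times in $[0,1]$.
\begin{enumerate}[\quad\rm(a)]
\item If $|\mu|\le c_0|k|$, or if $k=0$ and $|\mu|\le1$, then $\|e^{\mu Y}e^{-tA_k}\PP_kf\|_1\le Ct^{-1/2}\|e^{\mu Y}f\|$.
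\item If $\partial_tv+Av=\PP F$ on $[t',t]$ and $[F]_0\le R^C[v]_1+f$, then $[v(t)]_1\preceq[v(t')]_1+\sup_{[t',t]}(\|v\|+f)$.
\item For all $k$,\ \ $\|S_k(t,t')v\|_1\le CR(t-t')^{-1/2}e^{C_1R(t-t')}\|v\|$.
\item If $f=0$ for $Y<Y_1$ and $0\le\mu\le c_0|k|$, then $S_k(t,t')\PP_kf=v(t)+\int_{t'}^tS_k(t,t'')F(t'')\,dt''$, with
\[
\|e^{\mu(Y_1-Y)}v(t)\|_1\le C(t-t')^{-1/2}\|f\|,\qquad \|F(t)\|\le C_\mu R\,(t-t')^{-1/2}e^{-\mu Y_1}\|f\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $k=0$ this is a bound for the Dirichlet heat kernel. For $k\ne0$ we have $(z+A_k)^{-1}\PP_kf=\nabla_k^\perp\psi$, where $\psi\in H_0^2(\RR_+)$ and
\[
z\ip{\nabla_k\psi,\nabla_k\theta}+\ip{\Delta_k\psi,\Delta_k\theta}=\ip{f,\nabla_k^\perp\theta}\qquad\text{for all }\theta\in H_0^2 .
\]
Put $\tilde\psi=e^{\mu Y}\psi$ and $\theta=e^{\mu Y}\tilde\psi$, using first bounded approximations of the weight. Since $k^2\|\tilde\psi\|+|k|\|\tilde\psi'\|\le C\|\Delta_k\tilde\psi\|$, the two scalar products on the left are $(1+O(c_0))\|\nabla_k\tilde\psi\|^2$ and $(1+O(c_0))\|\Delta_k\tilde\psi\|^2$. For $c_0$ small and $|\arg z|\le3\pi/4$ we obtain
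\[
|z|\,\|\nabla_k\tilde\psi\|+|z|^{1/2}\|\Delta_k\tilde\psi\|\le C\|e^{\mu Y}f\| .
\]
The contour integral for $e^{-tA_k}$ gives (a).

(b), (c) By (a), $[e^{-tA}\PP F]_1\le Ct^{-1/2}[F]_0$. Since $A_k\ge k^2$, the Cauchy--Schwarz inequality in $k$ also gives $[e^{-tA}v]_1\le CR^{1/2}t^{-3/4}\|v\|$. Apply Duhamel's formula on the last piece of $[t',t]$ of length $R^{-C'}$, or on all of $[t',t]$ if it is shorter. For $C'$ large the term $R^C[v]_1$ is absorbed, which gives (b). The same argument on a piece of length $cR^{-2}$, with $\|L_kv\|\le C\|v\|_1$ and \eqref{crude}, gives (c).

(d) Take $v(t)=e^{-(t-t')A_k}\PP_kf$ and $F=RL_kv$. Use (a) and the bound $\|L_kv\|\le C_\mu\|e^{-\mu Y}v\|_1$, which follows from the decay of $B$.
\end{proof}

The next lemma transfers the spectral information on $L_k$ to $S_k$.

\begin{lemma}\label{dich}
Let $R$ be large and let all times lie in $[t_1,1]$.
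\begin{enumerate}[\quad\rm(a)]
\item For $k$ in a compact subset of $\RR\setminus\{0\}$,\ \ $\|S_k(t,t')\|\le Ce^{(1+\rho)R(G(t)-G(t'))}$.
\end{enumerate}
Let moreover $\alpha\in I$, $T-t'\ge\tau/2$, and $v(t)=S_\alpha(t,t')v_0$ for $t'\le t\le T$.
\begin{enumerate}[\quad\rm(a)]\setcounter{enumi}{1}
\item If $\|(1-\Pi(t'))v_0\|\le\|\Pi(t')v_0\|$, then $\|v(t)\|\le Ce^{-(1-\rho)R(G(T)-G(t))}\|v(T)\|$, and for each fixed $\sigma\ge0$
\[
v(T-\sigma/R)=\ip{v(T),\phi^*(T)}\big(e^{-\sigma\lambda(T)}\phi(T)+o(1)\big)\qquad(R\to\infty).
\]
The same holds for the adjoint propagator, with the direction of time reversed.
\item If $\Pi(T)v(T)=0$, then $\|v(t)\|\le Ce^{R(G(t)-G(t'))/2}\|v_0\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By conjugation we may assume $k>0$. The dilation $Y\mapsto kY$ identifies $\HH_k$ with a fixed space, on which $A_k$ is $k^2$ times a fixed operator and $L_k(t)$ is norm continuous in $(t,k)$. Write $L_k=L'+L''$, where $L'=-ik\PP_kB$ is skew-adjoint. The operator $L''v=-\PP_k(B_Yv_2e_1)$ is compact, because $\partial_Yv_2=-ikv_1$.

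The propagator $S'$ of $\partial_t+A_k-RL'$ is a contraction. Fix $M$, and let $0\le\sigma\le2M$. As $e^{-\sigma A_k/R}\to1$ strongly, the Dyson series shows that $S'(t+\sigma/R,t)\to e^{\sigma L'(t)}$ and $S_k(t+\sigma/R,t)\to e^{\sigma L_k(t)}$ strongly, together with their adjoints, uniformly in $(\sigma,t,k)$. Now expand $S_k-S'$ in powers of $L''$. Every term contains a compact factor, so $S_k-S'\to e^{\sigma L_k}-e^{\sigma L'}$ in norm. Therefore
\begin{equation}\label{three}
\|S_k(t+\sigma/R,t)-e^{\sigma L_k(t)}\|\le3\qquad\text{for }\sigma\le2M,\ R\ge R(M).
\end{equation}
Proposition \ref{layer}(c), Cauchy's formula and compactness in $(t,k)$ give $\eps>0$ such that
\[
\|e^{\sigma L_k}\|\le Ce^{\sigma((1+\rho)g-\eps)},\qquad \|e^{\sigma L_\alpha}-e^{\sigma\lambda}\Pi\|\le Ce^{\sigma g/4},\qquad \re\lambda\ge(1-\rho)g+\eps .
\]
Divide the time interval into steps of length $\sigma/R$ with $\sigma\in[M,2M]$, and use \eqref{crude} inside a step. For $M$ large, \eqref{three} and the first bound give (a).

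Let $a_j$ and $b_j$ be the norms of $\Pi v$ and $(1-\Pi)v$ at the $j$th division point. By \eqref{three} and the continuity of $\Pi$,
\[
|a_{j+1}-e^{\sigma\re\lambda}a_j|+b_{j+1}\le Ce^{\sigma g/4}(a_j+b_j)
\]
for $R\ge R(M)$, with $C$ independent of $M$. Let $M$ be large. If $b_j\le a_j$, then $a_{j+1}\ge\frac12e^{\sigma\re\lambda}a_j$ and $b_{j+1}\le Ce^{-cM}a_{j+1}$. This gives the inequality in (b). Since $M$ is arbitrary, it also gives $\|(1-\Pi)v\|=o(\|v\|)$ at the time $T-\sigma/R$, for any fixed $\sigma$. The asymptotic formula then follows from the strong convergence above. The proof for the adjoint is identical.

In case (c), the same observation shows that $a_j\le b_j$ for all $j$. Hence $a_{j+1}+b_{j+1}\le2Ce^{\sigma g/4}(a_j+b_j)$, which gives (c).
\end{proof}

Combining (a) with \eqref{crude} we get, for $0\le t'\le t\le1$ and $k$ in a compact subset of $\RR\setminus\{0\}$,
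\begin{equation}\label{Lambda}
\|S_k(t,t')\|\le Ce^{R(\Lambda(t)-\Lambda(t'))},\qquad \Lambda(t)=(1+\rho)G(t)+\min(t,t_1)^{1/2}.
\end{equation}
Note that $G\le\Lambda\le G+2\eta$ and $\inf\Lambda'>0$.

\section{Properties of the seeds}\label{s4}

We first describe the flow away from the wall. Let $\psi^\flat(X,Y)$ be the stream function of $u^\flat$ which vanishes for $Y<dR$, and put $w^\flat=\nabla^\perp(\chi e^{t\Delta}\psi^\flat)$. The heat flow of an eddy stays radial, so its self-interaction is a gradient, and that of a jet is zero. Distinct eddies and jets, their periodic images and the wall are at mutual distances at least $cR$. By the Gaussian decay of the heat kernel and of $B$,
\begin{equation}\label{flat}
[\mathcal E(w^\flat)]_0\ \text{ and }\ [w^\flat]_{1,\,Y<Y_0+lR}\ \text{ are negligible}.
\end{equation}
Moreover $[w^\flat]_1\le R^C$, $R\|\nabla w^\flat\|_{L^\infty}=O(1)$ and $\|w^\flat(t)-w^\flat(0)\|_{L^\infty}=O(R^{-2})$.

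\begin{lemma}\label{far}
There is a smooth divergence free field $w^s$, vanishing near the wall and equal to the seed at $t=0$, such that $[w^s]_1\le R^C\beta$ and, up to negligible terms,
\begin{align*}
\big[\mathcal E(w^\flat+w^s)-\beta^3(he^{i\alpha X}+{\rm c.c.})\big]_0&\preceq\beta^4+\beta^3e^{-RG(1)},\\
\sum_{|k|>1}\|(w^s)^k\|_{1,\,Y<dR/2}&\preceq\beta^3e^{-RG(1)} .
\end{align*}
Moreover $|m|+|m'|\preceq e^{-\alpha Y_0}$.
\end{lemma}

\begin{proof}
Let $\Psi$ solve, for $Y\in\RR$,
\[
(\partial_t-\Delta)\Delta\Psi=\mathcal F:=-R\,(V\partial_X\Delta\psi-V_{YY}\partial_X\psi),\qquad \Psi|_{t=0}=0,
\]
and put $w^s=\beta\chi Ve_1+\nabla^\perp\big(\chi(\beta^2\psi+\beta^3\Psi)\big)$. The functions $\psi$ and $\Psi$ contain only the frequencies $j\alpha$ with $j\equiv\pm1$ modulo $N$. All derivatives of $V$, $\psi$ and $\Delta\Psi$ are $O(R)$, and they are $O(Re^{-c|Y-Y_0|^2})$ for $|Y-Y_0|\ge4H$. Since $R^{1/2}\ll H\ll R$, the bound for $m$ follows from \eqref{m}. We have
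\begin{equation}\label{BS}
\Psi^k(Y)=-\frac1{2|k|}\int_\RR e^{-|k||Y-Y'|}\Delta_k\Psi^k(Y')\,dY' .
\end{equation}
By \eqref{N}, the modes with $|j|\ge N-1$ therefore contribute at most $e^{-RG(1)}$, with their derivatives, in the region $|Y-Y_0|\ge lR$.

For the frequency $\alpha$, integration by parts gives
\[
\frac d{dt}\int_\RR e^{\pm\alpha Y}\Delta_\alpha\Psi^\alpha\,dY=\int_\RR e^{\pm\alpha Y}\mathcal F^\alpha\,dY=\mp2i\alpha^2R\int_\RR e^{\pm\alpha Y}V_Y\psi^\alpha\,dY .
\]
Products between the two copies in the seed are negligible. The second copy contributes $-e^{-\alpha H}e^{\pm\alpha H}$ times the first. So the moment with the upper sign is negligible, and the one with the lower sign equals $-2\alpha m(t)$. By \eqref{BS}, up to negligible terms,
\[
\Psi^\alpha=0\quad\text{for }Y\ge Y_0+lR,\qquad \Psi^\alpha=m(t)e^{\alpha Y}\quad\text{for }0\le Y\le Y_0-lR .
\]

We now compute $\mathcal E(w^\flat+w^s)$. The terms of order $\beta^3$ in $w^s\cdot\nabla w^s$ are compensated by the equation for $\Psi$, and the other terms of this product are $\preceq\beta^4$. The interaction of $V$, $\psi$ and the high modes of $\Psi$ with $B$, $\chi'$ and $w^\flat$ is negligible or $\preceq\beta^3e^{-RG(1)}$. The interaction of $\Psi^\alpha$ with $w^\flat$ is negligible, by \eqref{flat}. There remains the interaction of $\Psi^\alpha$ with $B$ and $\chi'$. Up to a negligible term, its vorticity is $\beta^3$ times
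\[
m'\Delta_\alpha\xi-m\Delta_\alpha^2\xi+i\alpha Rm\,(B\Delta_\alpha\xi-B_{YY}\xi)=\curl h .\qedhere
\]
\end{proof}

The lower bound for the response rests on the two-constants theorem. If $f$ is holomorphic and $|f|\le Q$ in a bounded domain which contains a point $z$ and a segment $\Sigma$, then $|f(z)|\le Q^{1-\varpi}\sup_\Sigma|f|^\varpi$, where $\varpi>0$ depends only on the geometry, up to dilations.

\begin{lemma}\label{laplace}
Let $p$ be a function on $[0,T_*]$ which extends holomorphically to the disc $|t-t_1|<t_1/2$. Suppose that $|p|\le Q$ on the interval and on the disc, and that $|p(t_1)|\ge Qe^{-\eps R}$ for a fixed $\eps>0$. Put
\[
\Phi(D)=\int_0^{T_*}p(t)\,t^{-1/2}e^{-D^2/8t}\,dt,\qquad \Phi_1(D)=\frac d{dD}\big(e^{-\alpha D/2}\Phi(D)\big).
\]
Then for $R$ large there is $D\in[10,R^{3/5}]$ with $|\Phi_1(D)|\ge Qe^{-C\eps R}$, where $C$ is an absolute constant.
\end{lemma}

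\begin{proof}
Let $C'$ denote constants depending on $t_1$. For $z<0$, Fubini's theorem and the substitution $x=t_1/t$ give
\[
\int_{10}^\infty e^{z(D^2-100)/8t_1}\,\Phi(D)\,\frac D4\,dD=\int_0^{T_*}\frac{p(t)\,t^{-1/2}e^{-100/8t}}{1/t-z/t_1}\,dt=\int_{t_1/T_*}^\infty\frac{p(t_1/x)\,e(x)}{x-z}\,dx=:\mathcal C(z).
\]
Here $e$ is a fixed integrable function, holomorphic and without zeros in $\re x>0$. On $|x-1|\le\frac14$ we may push the path of integration onto the lower half circle. This continues $\mathcal C$, from above, to a function $\mathcal C_+$ which is bounded by $C'Q$ on
\[
\{|z|<3,\ \im z>\tfrac1{20}\}\cup\{|z+\tfrac32|<1\}\cup\{|z-1|<\tfrac18\}.
\]
In the same way we continue it from below to a function $\mathcal C_-$ on the reflected domain. These domains do not depend on $t_1$, and $\mathcal C_+(1)-\mathcal C_-(1)=2\pi i\,p(t_1)e(1)$. The two-constants theorem with $\Sigma=[-2,-1]$ yields
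\[
Qe^{-\eps R/\varpi}\le C'\sup_\Sigma|\mathcal C|\le C'\sup_{D\ge10}|\Phi(D)|,
\]
with an absolute constant $\varpi$. For $D\ge10$ we have $|\Phi|+|\Phi_1|\le C'Qe^{-D^2/9}$, so the range $D\ge R^{3/5}$ is negligible. We conclude by writing $e^{-\alpha D/2}\Phi(D)=-\int_D^\infty\Phi_1$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{response}}]
By Lemma \ref{far}, $\|h\|\preceq e^{-\alpha Y_0}$. So (a) follows from \eqref{Lambda} and Lemma \ref{stokes}(b). We prove (b) in three steps. The constants $C$ in the exponents are absolute.

{\it Step 1) Duality.} Let $z(t)=S_\alpha(T_*,t)^*\phi^*(T_*)$. Since $m(0)=0$,
\begin{equation}\label{dual}
\ip{w_L(T_*),\phi^*(T_*)}=-\beta^3\int_0^{T_*}m'q\,dt,\qquad q(t)=\ip{h_1,z(t)}+\int_t^{T_*}\ip{Rh_2-h_3,z}\,dt' .
\end{equation}
By Lemma \ref{dich}(b) for the adjoint,
\begin{equation}\label{z}
\|z(t)\|\le Ce^{-(1-\rho)R(G(t)-G(t_1))}\|z(t_1)\|\qquad(t_1\le t\le T_*).
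\end{equation}
For complex $t$ with $|t-t_1|<t_1/2$, define $S_\alpha(2t_1,t)$ by the Dyson series in powers of $L_\alpha$, along the segment from $t$ to $2t_1$. The Stokes semigroup is holomorphic and contractive in the right half plane. So, by Proposition \ref{layer}(b), $S_\alpha(2t_1,t)$ is holomorphic in $t$, with norm at most $e^{CR\sqrt{t_1}}$. Now $\ip{\cdot,z(t)}=\ip{S_\alpha(2t_1,t)\,\cdot,z(2t_1)}$. Using also \eqref{crude} for $t\le t_1$, we see that $q$ extends holomorphically to this disc, and that
\[
|q|\le Q:=e^{CR\sqrt{t_1}}\|z(t_1)\|\qquad\text{on the disc and on }[0,T_*].
\]

{\it Step 2) The value at $t_1$.} In this step $\lambda,\phi,\phi^*,h_2$ are taken at the time $t_1$. By Lemma \ref{dich}(b), $|\ip{\phi,z(t_1)}|\ge c\|z(t_1)\|$. The same lemma, \eqref{z} and dominated convergence give
\[
\frac{q(t_1)}{\ip{\phi,z(t_1)}}\longrightarrow\ip{h_1,\phi^*}+\int_0^\infty e^{-\sigma\lambda}\ip{h_2,\phi^*}\,d\sigma=\lambda^{-1}\ip{\lambda h_1+h_2,\phi^*}.
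\]
This limit is not zero. Otherwise the Fredholm alternative gives $\theta\in H^1_0(\RR_+)$ with $\lambda h_1+h_2=(\lambda-L_\alpha)\nabla_\alpha^\perp\theta$. Taking the curl, we find that $f=\xi-\theta$ solves the Rayleigh equation
\[
(\lambda+i\alpha B)\Delta_\alpha f=i\alpha B_{YY}f,\qquad f(0)=0 .
\]
As $\re\lambda>0$, this is a regular equation of second order. So $f$ is a multiple of the stream function of $\phi$, which is bounded. But $\xi$ is unbounded, a contradiction. Hence $|q(t_1)|\ge c\|z(t_1)\|$.

{\it Step 3) Choice of $D$ and $r$.} We apply Lemma \ref{laplace} to $p=qe^{-\alpha^2t/2}$ with $\eps=C\sqrt{t_1}$. This gives $D\in[10,R^{3/5}]$ with $|\Phi_1(D)|\ge Qe^{-CR\sqrt{t_1}}$. The heat kernel $\mathsf g_t$ of the line satisfies
\[
\int_\RR e^{-\alpha Y}\mathsf g_t(Y-Y')\,\mathsf g_t(Y-Y'')\,dY=e^{\alpha^2t/2}e^{-\alpha(Y'+Y'')/2}\,\mathsf g_{2t}(Y''-Y').
\]
Moreover $\psi^\alpha=e^{-\alpha^2t}\mathsf g_t*\psi_0^\alpha$, and
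\[
\psi_*^\alpha(Y_0+rx_2)=\frac{\alpha Nr}{4\pi}\int_\RR\varphi(|(x_1,x_2)|)\,e^{-i\alpha rx_1}\,dx_1 .
\]
We insert these formulas in \eqref{m}, and integrate by parts to remove the derivative from $V_*$. Up to a negligible term we get
\[
\int_0^{T_*}m'q\,dt=c_N\,Rr^3(1-e^{-2\alpha H})\,e^{-\alpha Y_0}\,\mathcal J(r),
\]
where $c_N\ne0$ and
\[
\mathcal J(r)=\int_{\RR^3}\Phi_1\big(D+r(x_3-x_2)\big)\,e^{-\alpha r(x_2+ix_1)}\,\varphi(|(x_1,x_2)|)\,\varphi(x_3)\,dx .
\]
Since $D\ge10$, the function $\mathcal J$ is holomorphic and $O(Q)$ in the disc $|r|<2/N$. Also $\mathcal J(0)$ is a fixed positive multiple of $\Phi_1(D)$. By the two-constants theorem there is $r\in[\frac1{2N},\frac1N]$ with $|\mathcal J(r)|\ge Qe^{-CR\sqrt{t_1}}$. Using \eqref{dual}, \eqref{z} at $t=T_*$ and the choice of $t_1$, we obtain
\[
\|w_L(T_*)\|\ge\beta^3e^{-\alpha Y_0}e^{R(G(T_*)-2\eta)} .
\]
For $T\in J(T_*)$, Lemma \ref{dich}(a) gives $\|w_L(T_*)\|\preceq e^{2\eta R}\big(\|w_L(T)\|+\beta^3e^{-\alpha Y_0}\big)$, and (b) follows.
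\end{proof}

\section{Estimates of the nonlinear terms}\label{s5}

In this section we follow a periodic unstable wave up to a size which does not depend on $R$. Let $\alpha\in I$ and $T\in[\tau,1]$, and put
\[
\Gamma(t)=G(T)-G(t),\qquad \WW(t)=e^{-(1-\rho)R\Gamma(t)} .
\]
The fields $\nabla_\alpha^\perp(Y^2P(Y)e^{-Y})$, with $P$ a polynomial, are dense in $\HH_\alpha$. We choose one of them, $\phi_0$, such that $\|(1-\Pi(T/2))\phi_0\|<\|\Pi(T/2)\phi_0\|$. By compactness, finitely many polynomials suffice for all $(\alpha,T)$. On $[T/2,T]$ let
\[
w^{(1)}=a\,S_\alpha(t,T/2)\phi_0,\qquad W^{(1)}=w^{(1)}e^{i\alpha X}+{\rm c.c.},
\]
where $a\in\mathbb C$. For $n\ge2$ let
\[
(\partial_t+A-RL)W^{(n)}=-R\sum_{j=1}^{n-1}\PP\big(W^{(j)}\cdot\nabla W^{(n-j)}\big),\qquad W^{(n)}(T/2)=0 .
\]
The frequencies of $W^{(n)}$ lie in $\alpha\ZZ\cap[-n,n]$. The constants $C$ of this section do not depend on $\delta$.

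\begin{proposition}\label{wave}
Let $\delta>0$ be small and suppose that $\|w^{(1)}(T)\|=\delta+o(1)$. Then for $R$ large
\begin{equation}\label{series}
\sum_k\|(W^{(n)})^k(t)\|_{L^\infty}+R^{-2}[W^{(n)}(t)]_1\le(C\delta\,\WW(t))^n,
\end{equation}
so that $W=\sum_nW^{(n)}$ solves \eqref{eq} on $[T/2,T]$. With $\mu=c_0\alpha_0$,
\begin{equation}\label{decay}
[e^{\mu Y}W^{(1)}(t)]_1+[e^{\mu Y}W(t)]_1\preceq e^{C\delta^2R}\,\WW(t).
\end{equation}
Finally there is $\zeta\in C_c^\infty(\RR_+)$, independent of $\alpha,T,\delta,R$, such that
\begin{equation}\label{Wmean}
\int_0^\infty W_1^0(T,Y)\,\zeta(Y)u^P(T,Y)\,dY\le-\delta^2/3 .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{dich}(b),
\begin{equation}\label{w1}
\|w^{(1)}(t)\|\le C\delta\,\WW(t),\qquad |a|\le C\delta\,\WW(T/2).
\end{equation}

{\it Step 1) Analytic norms.} Let $\vartheta_0\le\pi/8$ and $\vartheta_0/2\le\vartheta\le\vartheta_0$. Let $E_\vartheta$ be the space of holomorphic functions in the sector $|\arg Y|<\vartheta$ with
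\[
|f|_\vartheta=\sup_{|\theta|<\vartheta}\int_0^\infty|f(ye^{i\theta})|\,dy<\infty .
\]
We also use $\tilde E_\vartheta=E_\vartheta\oplus\mathbb C\delta_0$ with the sum norm, where $\delta_0$ is the Dirac mass at $Y=0$. Cauchy's formula in the variable $\log Y$ gives
\begin{equation}\label{cauchy}
|Yf'|_\vartheta\le C(\vartheta'-\vartheta)^{-1}|f|_{\vartheta'}\qquad(\vartheta<\vartheta').
\end{equation}
Let $k\in\alpha\ZZ$, and let $v\in\HH_k$ have vorticity $\omega\in E_\vartheta$. We write the Biot--Savart law along rays; for $k=0$ it reads $v_1=-\int_Y^\infty\omega$, $v_2=0$. This shows that, in the sector,
\begin{equation}\label{biot}
|v|\le C|\omega|_\vartheta,\qquad |v_2/Y|\le C|k|\,|\omega|_\vartheta ,
\end{equation}
and that $\|v\|\le C|\omega|_\vartheta$ if $k\ne0$. Also $v_1(0)=-\ell(\omega)$, where $\ell(\omega)=\int_0^\infty e^{-|k|Y}\omega\,dY$. We put $\omega^\sharp=\omega-\ell(\omega)\delta_0$.

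Let $\GG(t)$ be the semigroup of $\Delta_k$ with the condition $(\partial_Y+|k|)\omega|_{Y=0}=0$. It conserves $\ell$, and hence $\curl e^{-tA_k}v=\GG(t)\omega^\sharp$; compare \cite{Ma1}. Its kernel is the classical one for a Robin condition:
\[
e^{-k^2t}\big(\mathsf g_t(Y-Y')+\mathsf g_t(Y+Y')\big)+|k|e^{-|k|(Y+Y')}\erfc\Big(\frac{Y+Y'}{2\sqrt t}-|k|\sqrt t\Big).
\]
Recall that $|\erfc z|\le|e^{-z^2}|$ for $\re z\ge0$, and that $\erfc(-z)=2-\erfc z$. So, for $Y$ and $Y'$ on the same ray, the kernel is bounded by
\[
Ct^{-1/2}e^{-c|Y-Y'|^2/t}+2|k|\,e^{-c|k||Y+Y'|}\,\mathbf 1_{\{|Y+Y'|\le C|k|t\}} .
\]
Since $\min(|k|^{-1},|k|t)\le\sqrt t$, we obtain, for any bounded holomorphic multiplier $b$,
\begin{equation}\label{robin}
\begin{gathered}
\|\GG(t)\|_{\tilde E_\vartheta\to E_\vartheta}\le C_0,\qquad \|\GG(t)\|_{\tilde E_\vartheta\to L^2}\le C(t^{-1/4}+|k|^{1/2}),\\
\|b\,\GG(t)-\GG(t)b\|_{E_\vartheta\to E_\vartheta}\le C\sqrt t\,\sup|b'| .
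\end{gathered}
\end{equation}

{\it Step 2) Transport and diffusion.} Let $P(t,t')$ be the solution of
\[
P(t,t')=\GG(t-t')-ikR\int_{t'}^t\GG(t-t'')B(t'')P(t'',t')\,dt'' .
\]
We claim that, if $\vartheta_0$ is small and $R$ is large, then for all $k\in\alpha\ZZ$
\begin{equation}\label{P}
\|P(t,t')\|_{\tilde E_\vartheta\to E_\vartheta}\le3C_0\exp\big(\tfrac14g(\tau/2)\,R|k|(t-t')\big).
\end{equation}
This is clear for $k=0$. Let $k\ne0$ and $R|k|(t-t')\le M$, and put $b(t)=\exp(-ikR\int_{t'}^tB)$. In the sector $|\im B|\le C\vartheta_0$, so $|b|\le e^{C\vartheta_0M}$. The operator $b(t)\GG(t-t')$ satisfies the equation of $P$ up to the error
\[
\int_{t'}^t\big(\partial_tb(t'')\,\GG(t-t'')-\GG(t-t'')\,\partial_tb(t'')\big)\,\GG(t''-t')\,dt'' .
\]
By \eqref{robin} its norm is at most $C_MR^{-1/2}$. Gronwall's lemma gives $\|P\|\le C_0e^{C\vartheta_0M}+C_MR^{-1/2}$. Choose $M$ with $\log(3C_0)\le\frac14g(\tau/2)M$, and then $\vartheta_0$ and $R$ so that $\|P\|\le3C_0$. Iteration gives \eqref{P}.

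{\it Step 3) The linearized equation.} Let $(\partial_t+A_k-RL_k)v=RF$ with $F\in\HH_k$ and $|k|\le n$. Put $\omega=\curl v$ and $f=\curl F$. We have $\curl L_kv=-ikB\omega-B_{YY}v_2$ and $\ell(\omega)=0$. Therefore
\[
\omega(t)=P(t,T/2)\omega(T/2)+R\int_{T/2}^tP(t,t')\big(\mathcal K\omega+f^\sharp\big)\,dt',
\]
where
\[
\mathcal K\omega=-(B_{YY}v_2)^\sharp+ik\,\ell\big((B-B|_{Y=0})\omega\big)\delta_0 .
\]
By \eqref{biot}, and because $|k|Ye^{-|k|Y}\le1$, we have $|\mathcal K\omega|_\vartheta\le C|\omega|_\vartheta$ uniformly in $k$. Also $\mathcal K=0$ if $k=0$. For bounded $k\ne0$ and any $\eps>0$,
\begin{equation}\label{ehrling}
|\mathcal K\omega|_\vartheta\le\eps|\omega|_\vartheta+C_\eps\|v\| .
\end{equation}
For the second term of $\mathcal K$ this follows by integration by parts. For the first, note that if $|\omega|_\vartheta\le1$, then $v_2$ is bounded and Lipschitz in the sector. By Vitali's theorem it tends to $0$, uniformly on bounded sets, when $\|v\|\to0$.

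Write $|f|_{\vartheta,n}=\sup_t\WW(t)^{-n}|f(t)|_\vartheta$. By \eqref{P},
\[
|\omega|_{\vartheta,n}\le C\,\WW(T/2)^{-n}|\omega(T/2)|_\vartheta+\frac Cn\big(|\mathcal K\omega|_{\vartheta,n}+|f|_{\vartheta,n}\big).
\]
For $n=1$ and $v=w^{(1)}$, \eqref{ehrling} and \eqref{w1} give $|\omega|_{\vartheta,1}\le C\delta$. For $n\ge2$ and $v(T/2)=0$ we obtain
\begin{equation}\label{gain}
|\omega|_{\vartheta,n}\le\frac Cn\,|f|_{\vartheta,n} .
\end{equation}
Indeed, for large $n$ the term $\mathcal K\omega$ is absorbed directly. For the finitely many other $n$ we use \eqref{ehrling} and the bound $\|v(t)\|\le C\,\WW(t)^n|f|_{\vartheta,n}$. This bound follows from Lemma \ref{dich}(a), because $n(1-\rho)>1+\rho$.

{\it Step 4) Convergence.} Let $\omega^{(n)}=\curl W^{(n)}$, and let $x_n(\vartheta)$ be the sum of the norms $|\cdot|_{\vartheta,n}$ of its modes. We prove by induction that
\[
x_n(\vartheta)\le\frac{C_2\delta}{n^3}\Big(\frac{C_3\delta}{\vartheta_0-\vartheta}\Big)^{n-1}\qquad(\vartheta_0/2\le\vartheta<\vartheta_0).
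\]
The case $n=1$ fixes $C_2$. At order $n$ the source is $f=-\sum_jW^{(j)}\cdot\nabla\omega^{(n-j)}$. Write $W_2\partial_Y=(W_2/Y)\,Y\partial_Y$, and use \eqref{biot}. Apply \eqref{cauchy} to $\omega^{(n-j)}$ with $\vartheta'-\vartheta=(\vartheta_0-\vartheta)/(n-j+1)$. With \eqref{gain} this gives
\[
x_n(\vartheta)\le\frac Cn\sum_{j=1}^{n-1}\frac{j(n-j)}{j^3(n-j)^3}\,\frac{(C_2\delta)^2(C_3\delta)^{n-2}}{(\vartheta_0-\vartheta)^{n-1}} ,
\]
which closes the induction if $C_3$ is large.

The $L^\infty$ bound in \eqref{series} now follows from \eqref{biot}. Duhamel's formula with $\GG$ and the second bound in \eqref{robin} control the vorticity in $L^2$, at the cost of a factor $CRn^2$. This controls $[W^{(n)}]_1$, except for the $L^2$ norm of the zero mode. That mode solves the Dirichlet heat equation with source $-R\,\partial_Y\sum_j(W_1^{(j)}W_2^{(n-j)})^0$, in which only nonzero modes occur, and this costs one more factor $R$. So \eqref{series} holds.

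{\it Step 5) Decay in $Y$.} Let $x(t)=[e^{\mu Y}W(t)]_1$. Apply Lemma \ref{stokes}(a) to the equation for $W-W(T/2)$. By the decay of $B$ and of $\phi_0$, and by \eqref{series},
\[
x(t)\le R^C\,\WW(t)+C\delta R\int_{T/2}^t(t-t')^{-1/2}\,\WW(t')x(t')\,dt' .
\]
Substituting this inequality into itself gives $x\le R^C\WW+C\delta^2R^2\,\WW\int_{T/2}^t\WW x$. Since $\int\WW^2dt\le C/R$, Gronwall's lemma gives \eqref{decay} for $W$. For $W^{(1)}$ the integral term is absent.

{\it Step 6) The mean flow.} Let $\lambda$ and $\phi$ be taken at the time $T$. The real part of $\ip{L_\alpha\phi,\phi}=\lambda$ reads
\[
\re\lambda=-\int_0^\infty\partial_Yu^P(T,Y)\,\re(\phi_1\bar\phi_2)\,dY .
\]
Put $\theta=\zeta u^P(T,\cdot)$, where $\zeta$ is a cut-off equal to $1$ on $[\eps,1/\eps]$, with $|Y\zeta'|\le C$. Since $u^P(T,0)=0$, the derivative $\theta'$ stays bounded and tends to $\partial_Yu^P$ as $\eps\to0$. So we can fix $\eps$ such that $\int\theta'\re(\phi_1\bar\phi_2)\,dY\le-\frac12\re\lambda$ for all $(\alpha,T)$. The equation for the zero mode of $W^{(2)}$ gives
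\[
\int(W_1^{(2)})^0(T)\,\theta\,dY=\int_{T/2}^T\!\int(W_1^{(2)})^0\,\theta''\,dY\,dt+2R\int_{T/2}^T\!\int\theta'\,\re\big(w_1^{(1)}\overline{w_2^{(1)}}\big)\,dY\,dt .
\]
The first term on the right is $O(1/R)$. By Lemma \ref{dich}(b) and dominated convergence, the second equals
\[
\frac{\delta^2}{\re\lambda}\int\theta'\re(\phi_1\bar\phi_2)\,dY+o(1)\le-\frac{\delta^2}2+o(1).
\]
The field $W^{(1)}$ has no zero mode, and the terms with $n\ge3$ contribute $O(\delta^3)$. This proves \eqref{Wmean}.
\end{proof}

\section{Estimate of the remainder}\label{s6}

\begin{proof}[{\bf Proof of Proposition \ref{nonlinear}}]
(a) By \eqref{flat} and the energy estimate, which loses only a factor $e^{CR}$, the norm $\|w-w^\flat\|$ is negligible. By Lemma \ref{stokes}(b) and a continuity argument, so is $[w-w^\flat]_1$. Since $w^\flat(t)-w^\flat(0)\to0$ uniformly, (a) follows.

(b) Fix $\delta$ so small that Proposition \ref{wave} applies, and that $C\delta^2\le\eta$ in \eqref{decay} and in Step 5 below. Since $\alpha Y_0\le4\kappa R$, the hypothesis \eqref{hyp} gives
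\begin{equation}\label{beta}
\beta^3\le e^{-R(G(T)-5\kappa)},\qquad \beta^4\le e^{-R(G(T)+\kappa)} .
\end{equation}
By Proposition \ref{response}(a) and Lemma \ref{stokes}(a), with $\mu=c_0\alpha_0$,
\begin{equation}\label{WL}
[e^{\mu Y}W_L(t)]_1\preceq e^{R(7\eta-\Gamma(t))}\qquad(0\le t\le T).
\end{equation}

{\it Step 1) The approximate solution.} For $T/2\le t\le T$, Lemma \ref{dich}(a) gives
\[
\|w_L(t)-S_\alpha(t,T/2)w_L(T/2)\|\preceq e^{R(7\eta-G(T/2))} .
\]
By Lemma \ref{dich}(b) there is a unique decomposition $w_L(T/2)=a\phi_0+v_0$ with $\Pi(T)S_\alpha(T,T/2)v_0=0$, and $|a|\le C\,\WW(T/2)$. Hence $\|v_0\|_1\preceq e^{R(7\eta-\Gamma(T/2))}$. We define $W^{(1)}$ and $W$ as in Section \ref{s5}, with this $a$. Note that $G(T/2)=2^{-5/2}G(T)$, and that $2^{-5/2}$ and $(1-2^{-5/2})/2$ both exceed $\frac16$. So Lemma \ref{dich}(c) and Lemma \ref{stokes}(b) give
\begin{equation}\label{close}
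[W_L-W^{(1)}]_1\le e^{-RG(T)/6}\qquad\text{on }[T/2,T].
\end{equation}
In particular $\|w^{(1)}(T)\|=\delta+o(1)$, and Proposition \ref{wave} applies. We set
\[
w^a=w^\flat+w^s+\tilde W,\qquad \tilde W=\begin{cases}W_L,&0\le t\le T/2,\\ W+W_L-W^{(1)},&T/2\le t\le T.\end{cases}
\]
This field is continuous in time and has the same initial datum as $w$. By \eqref{decay} and \eqref{WL}, $[e^{\mu Y}\tilde W]_1\preceq e^{R(7\eta-\Gamma(t))}$.

{\it Step 2) Its error.} Put $\kappa'=c_0\kappa/2$. We claim that
\begin{equation}\label{res}
[\mathcal E(w^a)(t)]_0\le e^{-R(\Gamma(t)+\kappa')}\qquad(0\le t\le T).
\end{equation}
The source in \eqref{wL} cancels the main term in Lemma \ref{far}. By \eqref{beta}, the rest of $\mathcal E(w^\flat+w^s)$ is $\preceq e^{-R(G(T)+\kappa)}$. Every remaining term is $\preceq e^{R(7\eta-\Gamma(t))}$ times a small factor. This factor is
\begin{itemize}
\item $\beta$, for the interaction of $\tilde W$ with $w^s$;
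\item $e^{-\mu dR}=e^{-c_0\kappa R}$, for the interaction of $\tilde W$ with $w^\flat$, by \eqref{flat};
\item $e^{R(7\eta-\Gamma(T/2))}$, for $W_L\cdot\nabla W_L$ when $t\le T/2$;
\item $e^{-RG(T)/6}$, for $\tilde W\cdot\nabla\tilde W-W\cdot\nabla W$ when $t\ge T/2$, by \eqref{close}.
\end{itemize}
As $\eta\ll\kappa\ll G(T)$, this proves \eqref{res}.

Let $v=w-w^a$, and fix $\sigma_0\in(0,\tau/2)$ with $C_1\sigma_0\le\eta$. By \eqref{series} and \eqref{beta}--\eqref{close}, there is $\eps\in(0,\kappa'/2)$ such that $[w^s+\tilde W]_1\le e^{-\eps R}$ on $[0,T-\sigma_0]$. Let $[0,t_*]\subset[0,T-\sigma_0]$ be the largest interval on which $[v]_1\le e^{-\eps R}$. Steps 3 and 4 take place on this interval.

{\it Step 3) High frequencies near the wall.} The bound \eqref{Lambda} is not available for large $k$, so we show that these frequencies do not reach the layer. Let $d_j=(1+2^{-j})d/2$. We claim that for each $j\ge0$ there is $k_j$, independent of $R$, such that
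\begin{equation}\label{high}
\sum_{|k|>k_j}\|w^k(t)\|_{1,\,Y<d_jR}\preceq e^{R(C_1t-j\eps)} .
\end{equation}
We know that $[w]_{1,\,Y<dR}\le3e^{-\eps R}$, which gives the case $j=0$. Assume \eqref{high} for $j$, and let $|k|>k_{j+1}\ge2k_j$. The field $w-w(0)$ vanishes at $t=0$ and equals $w$ for $Y<dR$. It solves the linearized equation with source
\[
\PP\big(-R\,w\cdot\nabla w+\Delta w(0)-R(B\partial_Xw(0)+B_Yw_2(0)e_1)\big).
\]
We split the expression in the bracket at $Y=d_jR$. In the lower part only $w\cdot\nabla w$ is present, and one of its factors has frequency above $k_j$. So this part is $\preceq e^{R(C_1t-(j+1)\eps)}$, and by Lemma \ref{stokes}(c) so is its contribution. The upper part is $O(R^C)$. By Lemma \ref{stokes}(c) and (d) with $\mu=c_0k_{j+1}$, its contribution in $Y<d_{j+1}R$ is
\[
\preceq\exp\big(C_1R-c_0k_{j+1}(d_j-d_{j+1})R\big).
\]
Taking $k_{j+1}$ large proves the claim.

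The high modes of $w^a$ are controlled by \eqref{flat}, Lemma \ref{far} and \eqref{series}, since $\WW\le e^{-cR}$ for $t\le T-\sigma_0$. Moreover $B_Y$ is negligible for $Y\ge dR/2$. So there is $k^+$, independent of $R$, such that
\begin{equation}\label{kplus}
\sum_{|k|>k^+}\|B_Yv^k\|\le\mathcal R:=e^{-R(G(T)+\kappa')} .
\end{equation}

{\it Step 4) The estimate up to $T-\sigma_0$.} We have $v(0)=0$ and
\[
(\partial_t+A-RL)v=\PP(F^\flat+F),\qquad F^\flat=-R(w^\flat\cdot\nabla v+v\cdot\nabla w^\flat),
\]
where, by \eqref{res}, $[F]_0\le\mathcal Re^{R\Lambda(t)}+CRe^{-\eps R}[v]_1$. Put $\mathcal N=\sup_{t\le t_*}e^{-R\Lambda(t)}\|v(t)\|$. By Lemma \ref{stokes}(b),
\begin{equation}\label{v1}
[v(t)]_1\preceq(\mathcal N+\mathcal R)\,e^{R\Lambda(t)} .
\end{equation}
Hardy's inequality and $\partial_Yv^k_2=-ikv^k_1$ give $\|B_Yv_2^k\|\le C|k|\,\|v^k\|$. Fix $k^->0$ with $Ck^-\le\frac12\inf\Lambda'$.

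For $k^-\le|k|\le k^+$ we use Duhamel's formula and \eqref{Lambda}. By \eqref{flat}, $F^\flat$ is supported in $Y\ge dR$, up to a negligible multiple of $[v]_1$. So Lemma \ref{stokes}(d) gains a factor $e^{-c_0k^-dR}$ in its contribution to $B_Yv^k$. Together with \eqref{kplus} and \eqref{v1} we obtain, for some $\eps'>0$,
\[
[F]_0+\sum_{|k|\ge k^-}\|B_Yv^k\|\preceq(\mathcal R+e^{-\eps'R}\mathcal N)\,e^{R\Lambda(t)} .
\]
On the other hand $|\ip{F^\flat,v}|\le R\|\nabla w^\flat\|_{L^\infty}\|v\|^2=O(\|v\|^2)$. So the energy identity gives
\[
\frac d{dt}\|v\|\le R\Lambda'\|v\|+[F]_0+R\sum_{|k|\ge k^-}\|B_Yv^k\| .
\]
Thus $\mathcal N\preceq\mathcal R+e^{-\eps'R}\mathcal N$, and so $\mathcal N\preceq\mathcal R$. By \eqref{v1}, $[v]_1\preceq e^{R(2\eta-\kappa')}$ on $[0,t_*]$. This is much smaller than $e^{-\eps R}$, and therefore $t_*=T-\sigma_0$.

{\it Step 5) The final interval.} On $[T-\sigma_0,T]$ we use only the energy inequality
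\[
\frac12\frac d{dt}\|v\|^2+\|\nabla v\|^2\le\big(C_1R+O(1)\big)\|v\|^2+R\|w^s+\tilde W\|_{L^\infty}\|v\|\,\|\nabla v\|+\|\mathcal E(w^a)\|\,\|v\| .
\]
By \eqref{series} and \eqref{close}, $R^2\int\|w^s+\tilde W\|_{L^\infty}^2dt\le C\delta^2R+1$, with $C$ as in Section \ref{s5}. Gronwall's lemma gives
\[
\|v(T)\|\preceq\exp\big(R(2\eta-\kappa'+C_1\sigma_0+C\delta^2)\big)\le e^{R(4\eta-\kappa')}\longrightarrow0 .
\]
On the support of $\zeta$, the zero mode of $w^a(T)$ equals $W^0(T)$ up to a negligible term. So \eqref{mean} follows from \eqref{Wmean}.
\end{proof}

\section{Appendix}

Here we prove Proposition \ref{layer}. The integral identities and the long wave expansion below are classical tools for the Rayleigh equation, going back to Rayleigh, Fj{\o}rtoft and Tollmien; see \cite{DR}.

{\it Step 1) Definition of $U$.} Let $\chi_1$ be smooth, flat at $0$, with values in $(0,1]$ on $(0,\infty)$, and equal to $1$ on $[1,\infty)$. For small $\eps_0>0$ and $0<\theta<t_1/4$, put $b(t)=t^{-1/2}-\frac{\sqrt\pi}2\eps_0$ and
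\[
B(t,Y)=-\int_0^t\chi_1(t'/\theta)\,b(t')\,\frac{e^{-Y^2/4(t-t')}}{\sqrt{\pi(t-t')}}\,dt',\qquad U(t)=-B(t,0).
\]
Then $B$ solves the heat equation, with wall shear $B_Y(t,0)=\chi_1(t/\theta)b(t)$. This shear is smooth, flat at $0$, and lies in $(0,t^{-1/2}]$ for $t>0$. So $u^P=B+U$ solves \eqref{prandtl}, and (a) holds; the bound for $B_Y$ comes from comparison with $t^{-1/2}e^{-Y^2/4t}$.

Let $B^0$ be given by the same formula without $\chi_1$. With $z=Y/\sqrt t$ and $\eps=\eps_0\sqrt t$, we have $B^0=F_\eps(z)-F_\eps(\infty)$, where
\[
F_\eps(0)=0,\qquad F_\eps'=e^{-z^2/4}-\tfrac{\sqrt\pi}2\,\eps\erfc(z/2),\qquad F_\eps''=\tfrac12(\eps-z)e^{-z^2/4},\qquad F_\eps(\infty)=\sqrt\pi-\eps .
\]
The difference $B-B^0$ is an integral over $t'\in[0,\theta]$. This gives (b). It also shows that $B\to B^0$ as $\theta\to0$, with all $Y$ derivatives and uniform Gaussian bounds, for $t\ge t_1$.

We first prove (c) for $B^0$, and we may assume $k>0$. The operator $L_k$ is a compact perturbation of a skew-adjoint one, so its spectrum in $\{\re z>0\}$ consists of isolated eigenvalues. They are the numbers $\lambda=-ik(c-F_\eps(\infty))$ for which, with $F=F_\eps$ and $a=k\sqrt t$, the problem
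\begin{equation}\label{ray}
(F-c)(\psi''-a^2\psi)=F''\psi,\qquad \psi\in H_0^1(\RR_+),\qquad \im c>0,
\end{equation}
has a nonzero solution.

{\it Step 2) Both $c$ and $a$ are small.} Let $d\mu=|\psi|^2|F-c|^{-2}dz$. Multiplying \eqref{ray} by $\bar\psi/(F-c)$ gives
\[
\int F''d\mu=0,\qquad \|\psi'\|^2+a^2\|\psi\|^2=-\int F''\,(F-c_*)\,d\mu\quad\text{for every }c_*\in\RR .
\]
Suppose that $|c|>2\eps$. On $[0,\eps]$ we then have $|F-c|\ge\eps$ and $|\psi|^2\le z\|\psi'\|^2$. Hence
\[
\|\psi'\|^2\le\sqrt\pi\int|F''|\,d\mu=2\sqrt\pi\int_0^\eps F''d\mu\le\eps\|\psi'\|^2,
\]
which is absurd. So $|c|\le2\eps$.

Next let $K_\eps=-F''/(F-F(\eps))\ge0$. For $c_*=2\re c-F(\eps)$ we have $(F-F(\eps))(F-c_*)\le|F-c|^2$, and so
\[
\|\psi'\|^2+a^2\|\psi\|^2\le\int K_\eps|\psi|^2dz .
\]
Now $K_\eps\to K_0$ uniformly. Also $\int K_0|\psi|^2\le\|\psi'\|^2$, because $F_0$ is a positive solution of $F_0''+K_0F_0=0$. Therefore $a\to0$ as $\eps\to0$.

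{\it Step 3) The dispersion relation.} Write $c=F(z_c)$ with $z_c$ near $0$; then $\im c=(1+o(1))\im z_c$. Call a function \emph{regular} if it is holomorphic in $(a,z_c,\eps)$ near $0$ and real for real arguments. For fixed $z>0$, the solution $\psi\sim e^{-az}$ of the differential equation in \eqref{ray} is regular. This follows from its Volterra equation and the Gaussian decay of $F''$. In a fixed disc around $z=0$, the method of Frobenius gives
\[
\psi=A_2P_2(z)+(z-z_c)P_1(z)\Big(A_1+A_2\frac{F''(z_c)}{F'(z_c)}\log(z-z_c)\Big),
\]
where $A_1,A_2,P_1,P_2$ are regular, the $P_j$ are holomorphic in $z$, and $P_j(z_c)=1$.

For $a=0$ we have $\psi=(F-c)/(F(\infty)-c)$. So $A_2$ vanishes for $a=0$, and $A_1(0)=\pi^{-1/2}$. For $z_c=\eps=0$, integration of $(F_0\psi'-F_0'\psi)'=a^2F_0\psi$ gives
\[
A_2=\psi(0)=a^2\int_0^\infty F_0\psi\,dz=\sqrt\pi\,a+O(a^2).
\]
If $\im z_c>0$, then $\log(-z_c)=\log z_c-i\pi$. So the condition $\psi(0)=0$ takes the form
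\begin{equation}\label{disp}
z_c\big(1+a\,q\,(\eps-z_c)(\log z_c-i\pi)\big)=a\,p,
\end{equation}
where $p$ and $q$ are regular, $p(0)=\pi$ and $q(0)=\pi/2$.

For small $a$ and $\eps$ there is no root with $|z_c|\le a$. Hence every small root satisfies $z_c=\pi a(1+o(1))$. By Rouch\'e's theorem there is exactly one root with $|z_c/a-\pi|<1$, and it is simple. To find its imaginary part, replace $i\pi$ by $i\pi\sigma$ in \eqref{disp}, with $0\le\sigma\le1$. The root is real for $\sigma=0$, by uniqueness, and
\[
\partial_\sigma z_c=i\pi aq\,z_c(\eps-z_c)(1+o(1)).
\]
Therefore
\[
\im c=\tfrac{\pi^3}2\,a^2\big(\eps-\pi a+o(\eps+a)\big).
\]
When this is positive we get exactly one eigenvalue, and otherwise none. The eigenvalue is algebraically simple: its eigenspace is a line, and a simple zero of $\psi(0)$ gives a simple pole of the resolvent.

Put $\alpha_0=3\eps_0/4\pi$ and $g_0=\pi^3\alpha_0^3\eps_0/8$, and write $k=x\alpha_0$. We have shown that there is no eigenvalue with $\re\lambda>0$ for $x\ge2$. For $0<x\le2$ the only candidate satisfies
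\[
\re\lambda=k\im c=g(t)\big(x^3(4-3x)+o(1)\big)\qquad(\eps_0\to0),
\]
uniformly in $t\in(0,1]$. The function $x^3(4-3x)$ has its maximum $1$ at $x=1$, and it is at least $1-7\rho^{4/3}>1-\rho/2$ for $k\in I$. So (c) holds for $B^0$ if $\eps_0$ is small, and the choice of $\eps_0$ does not depend on $t_1$.

{\it Step 4) Return to $B$.} For $t\ge t_1$, every eigenvalue of $L_k(t)$ satisfies $\re\lambda\le C\min(|k|,|k|^{-1})$, uniformly in $\theta$. The first bound follows from the energy identity and Hardy's inequality. The second follows from the Rayleigh equation, which gives $k^2\im c\le\|B_{YY}\|_{L^\infty}$. So only a compact set of $k\ne0$ matters in (c). On this set $L_k(t)$ converges in norm as $\theta\to0$, uniformly for $t\in[t_1,1]$. The spectrum is upper semicontinuous, and isolated simple eigenvalues persist. Hence (c) holds for $B$ when $\theta$ is small. \qed

\begin{thebibliography}{99}

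\bibitem{AWXY} R. Alexandre, Y.-G. Wang, C.-J. Xu and T. Yang, Well-posedness of the Prandtl equation in Sobolev spaces, \emph{J. Amer. Math. Soc.} 28 (2015).

\bibitem{BG} D. Bian and E. Grenier, Instability of shear layers and Prandtl's boundary layers, arXiv:2401.15679.

\bibitem{BW} K. W. Brinckman and J. D. A. Walker, Instability in a viscous flow driven by streamwise vortices, \emph{J. Fluid Mech.} 432 (2001).

\bibitem{CXX} X.-D. Cao, C.-J. Xu and Y. Xu, Analytic smoothing effect for a model of Kolmogorov--Prandtl type equations, arXiv:2509.23272.

\bibitem{Co} S. J. Cowley, Laminar boundary-layer theory: a 20th century paradox?, in \emph{Mechanics for a New Millennium}, Kluwer, 2001.

\bibitem{DG} H. Dietert and D. G\'erard-Varet, Well-posedness of the Prandtl equations without any structural assumption, \emph{Ann. PDE} 5 (2019).

\bibitem{DR} P. G. Drazin and W. H. Reid, \emph{Hydrodynamic Stability}, second edition, Cambridge University Press, 2004.

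\bibitem{GD} D. G\'erard-Varet and E. Dormy, On the ill-posedness of the Prandtl equation, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{GMM1} D. G\'erard-Varet, Y. Maekawa and N. Masmoudi, Gevrey stability of Prandtl expansions for 2-dimensional Navier--Stokes flows, \emph{Duke Math. J.} 167 (2018).

\bibitem{GMM2} D. G\'erard-Varet, Y. Maekawa and N. Masmoudi, Optimal Prandtl expansion around a concave boundary layer, \emph{Anal. PDE} 17 (2024).

\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{GN1} E. Grenier and T. T. Nguyen, $L^\infty$ instability of Prandtl layers, \emph{Ann. PDE} 5 (2019).

\bibitem{GN2} E. Grenier and T. T. Nguyen, On nonlinear instability of Prandtl's boundary layers: the case of Rayleigh's stable shear flows, arXiv:1706.01282.

\bibitem{JLY} H. Jia, Z. Lei and C. Yuan, Global well-posedness and regularity of the dynamical Prandtl equation, arXiv:2606.13134.

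\bibitem{KVW} I. Kukavica, V. Vicol and F. Wang, The inviscid limit for the Navier--Stokes equations with data analytic only near the boundary, \emph{Arch. Ration. Mech. Anal.} 237 (2020).

\bibitem{LWX} W.-X. Li, D. Wu and C.-J. Xu, Gevrey class smoothing effect for the Prandtl equation, \emph{SIAM J. Math. Anal.} 48 (2016).

\bibitem{Ma1} Y. Maekawa, Solution formula for the vorticity equations in the half plane with application to high vorticity creation at zero viscosity limit, \emph{Adv. Differential Equations} 18 (2013).

\bibitem{Ma2} Y. Maekawa, On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane, \emph{Comm. Pure Appl. Math.} 67 (2014).

\bibitem{MW} N. Masmoudi and T. K. Wong, Local-in-time existence and uniqueness of solutions to the Prandtl equations by energy methods, \emph{Comm. Pure Appl. Math.} 68 (2015).

\bibitem{NN} T. T. Nguyen and T. T. Nguyen, The inviscid limit of Navier--Stokes equations for analytic data on the half-space, \emph{Arch. Ration. Mech. Anal.} 230 (2018).

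\bibitem{OS} O. A. Oleinik and V. N. Samokhin, \emph{Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.

\bibitem{QR} L. Quarisa and J. L. Rodrigo, Full instability of boundary layers with the Navier boundary condition, arXiv:2310.14999.

\bibitem{SC} M. Sammartino and R. E. Caflisch, Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space, I and II, \emph{Comm. Math. Phys.} 192 (1998).

\end{thebibliography}

\end{document}
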